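\documentclass[12pt,a4paper]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm,enumerate,tikz}

\let\phi\varphi
\let\epsilon\varepsilon
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathcal P}
\newcommand{\DD}{\mathcal D}
\newcommand{\CC}{\mathcal C}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\Per}{\operatorname{Per}}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Failure of the Bernstein and Liouville theorems in periodic media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The homogenized area of a periodic Riemannian metric is its stable norm in
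codimension one, which may have corners at rational classes. We use such
corners to construct minimizers that are not plane-like. For every $n\ge3$
there are real analytic periodic metrics on $\R^{n+1}$, arbitrarily
$C^1$-close to the Euclidean one, with an area-minimizing entire graph that
has small gradient and deviates linearly from every hyperplane. Likewise, the
Liouville theorem of Moser and Struwe fails for an open set of periodic
integrands $f(x,u,p)$ in three independent variables.
\end{abstract}

\section{Introduction}

A $\Z^{n+1}$-periodic Riemannian metric on $\R^{n+1}$ determines the
\emph{stable norm} on $H_n(T^{n+1},\R)\simeq\R^{n+1}$. This norm is the
surface energy that area-minimizing hypersurfaces see at large scales. In
every direction there are minimizers that are \emph{plane-like}, i.e.\ at
bounded distance from a hyperplane \cite{CL}. The Bernstein problem for
periodic metrics asks for a converse: is every area-minimizing entire graph
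plane-like? For the Euclidean metric this is true if $n\le7$, and it is true
in all dimensions for graphs with bounded gradient \cite{M1}. We show that
neither statement survives a small periodic perturbation.

Call a function $v\colon\R^n\to\R$ \emph{asymptotically nonflat} if
$$
 \liminf_{r\to\infty}\ \frac1r\,\inf_{\ell\text{ affine}}\
 \sup_{|x|\le r}|v(x)-\ell(x)|>0\,.
$$
A graph is called \emph{area-minimizing} if the region below it minimizes
perimeter with respect to all compactly supported changes.

\begin{theorem}\label{t:metric}
Let $n\ge3$, $0<\gamma<1$ and $\epsilon>0$. There exist a real analytic,
conformally flat, $\Z^{n+1}$-periodic metric $g$ on $\R^{n+1}$ with
$\|g-g_{\rm eucl}\|_{C^{1,\gamma}}<\epsilon$, and a smooth, asymptotically
nonflat function $w\colon\R^n\to\R$ with $|\nabla w|<\epsilon$, such that the
graph of $w$ is area-minimizing for $g$.
\end{theorem}

We deduce this from a result on the variational problems of Moser \cite{M2}.
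Here $f(x,u,p)$ is $\Z^{n+1}$-periodic in $(x,u)$ and uniformly convex in $p$,
and $u\colon\R^n\to\R$ is a \emph{minimal solution} if no compactly supported
variation decreases $\int f(x,u,\nabla u)\,dx$.

\begin{theorem}\label{t:moser}
There exist $V\in C^\infty(T^4)$ and $\epsilon>0$ such that every integrand
\begin{equation}\label{e:f}
 f(x,u,p)=\tfrac12|p|^2+V(x,u)+h(x,u,p)
\end{equation}
with $h$ smooth and $\|h\|_{C^3(T^4\times\R^3)}<\epsilon$ has an
asymptotically nonflat minimal solution $u\colon\R^3\to\R$. The first and
second derivatives of $u$ are bounded, uniformly in $h$.
\end{theorem}

In particular the potential can be taken to be a trigonometric polynomial.
Adding dummy variables, we obtain for every $n\ge3$ an equation
$\Delta u=V_u(x,u)$ with a minimal solution that has bounded gradient but no
average slope.

Moser \cite{M2} proved that a minimal solution without self-intersections on
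the torus is plane-like and has bounded gradient. Bangert \cite{Ba} classified
these solutions and raised the question of which growth conditions exclude
self-intersections; see \cite{JV} and \cite{FV} for partial results and for
the relation to De Giorgi's conjecture. Moser and Struwe \cite{MS}, extending
a linear result of Avellaneda and Lin \cite{AL}, proved that minimal solutions
of linear growth are plane-like if $f$ does not depend on $u$.
Theorem~\ref{t:moser} shows that this restriction cannot be removed, and that
a gradient bound does not exclude self-intersections. To my knowledge, no
minimal solution with bounded gradient that fails to be plane-like was known
in any dimension. The counterexamples to De Giorgi's conjecture in \cite{DKW}
are bounded. The nonflat minimal graphs of \cite{BDG} for $n\ge8$, and their
anisotropic analogues \cite{MY} for $n\ge4$, have unbounded gradient. We do
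not treat the case $n=2$, nor Bangert's question for solutions that are already
known to be plane-like.

These questions are tied to the differentiability of the stable norm. If the
homogenized integrand were smooth and uniformly convex, every Lipschitz
blow-down would be affine by the De Giorgi--Nash theorem. Auer and Bangert
\cite{AB} proved that the stable norm is differentiable at totally irrational
classes. At rational classes it can have corners, which are facets of the
Wulff shape, see \cite{Se}, \cite{CGN}. Our examples show that these corners
are not harmless. The closest earlier result known to me is Mooney's singular
Lipschitz minimizer of a degenerate convex functional $\int F(\nabla u)$ in
$\R^4$ \cite{Mo}; for the planar theory of such functionals see \cite{DS},
\cite{LT}. An example of that kind does not by itself give a periodic one. We
can prescribe the homogenized integrand only approximately, and every convex
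integrand is a limit of smooth, uniformly convex ones, for which the Liouville
theorem holds.

Here is an outline of the proof. In the spirit of Hedlund's example
\cite{He}, the potential has narrow valleys along finitely many periodic
families of hyperplanes. The homogenized integrand is then nearly polyhedral.
We want to trap a minimizer between two piecewise linear, saddle-shaped cones
$U^*\le U$ made of these hyperplanes. Consider the upper bound. On a face of
$U$ the corner of the integrand pins the minimizer: a terrace above the face
costs energy proportional to its perimeter. Concave creases of $U$ only help.
Along convex creases, however, the minimizer is rounded off, and this error
could accumulate over the scales. To prevent this we bevel the convex creases,
away from the origin, with additional hyperplanes, so as to obtain a strict
supersolution. This requires every convex crease to be a sector of angle less
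than $\pi$. It also requires $n\ge3$, since strictness comes from the direction
orthogonal to the three slopes that meet at a bevel. We compare the minimizer
with the supersolution by removing a single layer of height one. At scale $r$
the errors are then small multiples of $r^2$ rather than $r^3$, and an
induction from large scales to small ones closes without any loss in height.

The cone $U$ is a polyhedral relative of the hyperbolic hedgehog with four
horns of Martinez-Maure \cite{MM} and of Panina's hyperbolic polytopes
\cite{Pa}, which guided its construction. The relevance of such saddles to
degenerate problems in dimension three is discussed in \cite{Mo}.

In Section~\ref{s:2} we state the properties of the barriers, and in
Section~\ref{s:3} we construct them. Section~\ref{s:4} defines the potential
and estimates the energy of one layer. Section~\ref{s:5} contains the
comparison argument and the induction over scales. The two theorems are proved
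in Section~\ref{s:6}.

\section{Polyhedral Barriers}\label{s:2}

\subsection{Slopes and fluxes}

We identify linear forms on $\R^3$ with their gradients. Let $\PP\subset\R^3$
be a finite set of \emph{slopes}, with \emph{weights} $F\colon\PP\to\R$. For
$p\in\PP$ put
$$
 C_p=\big\{q\in\R^3\bigm| F(p')\ge F(p)+q\cdot(p'-p)\text{ for all }
 p'\in\PP\big\}\,.
$$
Adding two of these inequalities gives
\begin{equation}\label{e:mono}
 (q-q')\cdot(p-p')\ge0\qquad\text{for } q\in C_p,\ q'\in C_{p'}\,.
\end{equation}

A continuous function $N\colon\R^3\to\R$ is \emph{polyhedral} if it is affine
on each of finitely many polyhedra covering $\R^3$. A two-dimensional face
across which $\nabla N$ jumps is a \emph{crease}. It is \emph{convex} or
\emph{concave} according as $N$ is locally the maximum or the minimum of the
two adjacent pieces. We call $N$ \emph{admissible} if all its pieces have the
form $p\cdot x+j$ with $p\in\PP$, $j\in\Z$. A \emph{rational plane} is a plane
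$\{k\cdot x=j\}$ with $k\in\Z^3$, $j\in\Z$.

\begin{definition}
A \emph{flux} for $N$ on a bounded set is a vector field $q$ that is affine on
each component of the complement of finitely many rational planes and
satisfies $q(x)\in C_{\nabla N(x)}$ almost everywhere. It has
\emph{margin} $\mu\ge0$ if the closed ball $\overline B(q(x),2\mu)$ lies in
$C_{\nabla N(x)}$ almost everywhere.
\end{definition}

The divergence of a flux is a measure. On an interface whose unit normal
$\mathbf n$ points from the side of $q_-$ to the side of $q_+$, it has surface
density $(q_+-q_-)\cdot\mathbf n$. By \eqref{e:mono}, \emph{this density is
nonpositive on every concave crease of $N$, for every flux}.

\subsection{The barriers}\label{s:2.2}

Let $\sigma(x_1,x_2,x_3)=(-x_2,x_1,x_3)$, and put $v^*=-v\circ\sigma$ for a
function $v$ on $\R^3$. Cubes are closed and parallel to the axes, and
$\widehat Q$ denotes the cube concentric with $Q$ and three times as large.

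\begin{proposition}\label{p:barrier}
There exist a finite set $\PP\subset\Z^3$ with weights $F$, both invariant
under $p\mapsto p^*$, admissible functions $U\le M$, a cube $G$ centred at
$0$, numbers $\mu\in(0,\frac12]$ and $\nu>0$, and $D,L\in\N$ with the
following properties.
\begin{enumerate}[(a)]
\item $U$ is positively homogeneous, $U^*\le U$ and $U^{**}=U$. On the plane
$x_3=0$ both $U$ and $U^*$ equal $D(|x_1|-|x_2|)$.
\item $M=U$ near $0$, and $M$ has a flux on $\widehat G$ with $\dv q\le-\nu$.
\item Every point $x\notin\operatorname{int}G$ with $M(x)=U(x)$ has a
neighbourhood on which $U$ or $M$ has a flux of margin $\mu$ with $\dv q\le0$.
\item $U$ and $M$ are $(L-1)$-Lipschitz for the norm $|\cdot|_\infty$. The six
vectors $p=\pm20Le_i$ belong to $\PP$, and each of their sets $C_p$ contains a
closed ball of radius one.
\end{enumerate}
\end{proposition}

The proof occupies Section~\ref{s:3}. For later use we fix some further data.
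By (c) and compactness there are finitely many cubes $Q_i$ with
$\widehat Q_i\subset4G$, functions $N_i\in\{U,M\}$, and $\gamma_0>0$ such that
$N_i$ has a flux on $\widehat Q_i$ of margin $\mu$ with $\dv q\le0$, and
\begin{equation}\label{e:gap}
 M\ge U+\gamma_0\qquad\text{on }\
 (\widehat G\smallsetminus G)\smallsetminus\textstyle\bigcup_iQ_i\,.
\end{equation}
We fix these fluxes, the flux in (b), and the centres of the six balls in (d).
Let $q_{\max}$ be a bound for all of them. In Sections \ref{s:4} and
\ref{s:5} the letter $C$ denotes constants that depend only on the data of
this subsection.

\section{A Saddle-Shaped Cone in Dimension Three}\label{s:3}

We work with rational slopes and clear denominators at the end.

\subsection{The cone}

Let $t=1/100$ and consider the linear forms
\begin{align*}
 H_1&=x_1+x_2-x_3, & A_1&=\tfrac12x_2-tx_3,\\
 H_2&=-x_1+x_2+x_3, & A_2&=-\tfrac12x_1+tx_3,\\
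 H_3&=-x_1-x_2-x_3, & A_3&=-\tfrac12x_2-tx_3,\\
 H_4&=x_1-x_2+x_3, & A_4&=\tfrac12x_1+tx_3.
\end{align*}
Let $A_k'$ be obtained from $A_k$ by replacing $t$ with $-t$, and let $\PP_0$
consist of the twelve forms $H_k,A_k,A_k'$. The operation $*$ raises each
index by one, modulo four. The map $\varsigma(x)=(-x_1,x_2,-x_3)$ interchanges
$$
 H_1\leftrightarrow H_2,\quad H_3\leftrightarrow H_4,\quad
 A_1\leftrightarrow A_1',\quad A_3\leftrightarrow A_3',\quad
 A_2\leftrightarrow A_4',\quad A_4\leftrightarrow A_2'.
$$
Write $\vee$ for maximum and $\wedge$ for minimum, and put
$$
 H=(H_1\vee H_2)\wedge(H_3\vee H_4),\qquad
 A=(A_1\vee A_2)\wedge(A_3\vee A_4).
$$
On the cone $\CC=\{|x_1|,|x_2|\le x_3\}$ we have
$H_1\vee H_3\le H_2\wedge H_4$, and on $\partial\CC$ both sides equal $H$.
Since $H\circ\varsigma=H$, we obtain a continuous function by setting
$$
 U=\begin{cases}
  H_2\wedge H_4\wedge(H_1\vee H_3\vee A)&\text{on }\CC,\\
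  U\circ\varsigma&\text{on }-\CC,\\
  H&\text{elsewhere.}
 \end{cases}
$$
It is invariant under $\sigma^2$ and $\varsigma$. We call the four maps which
these generate the \emph{symmetries} of $U$.

We have $A^*=(A_2\wedge A_3)\vee(A_4\wedge A_1)\le A$, and similarly
$H^*\le H$. On $\CC$ the functions $U$ and $U^*$ are the truncations of $A$
and $A^*$ between the same two bounds. Since $U^*$ is also
$\varsigma$-invariant, $U^*\le U$ everywhere. For $x_3=0$ we have
$H=H^*=|x_1|-|x_2|$. This gives part (a) of Proposition~\ref{p:barrier}.

We describe $U$ in the plane $x_3=1$, using the coordinates $(x_1,x_2)$. Points
and segments in this plane also stand for the rays and sectors they span. Put
\begin{gather*}
 O=(0,4t),\qquad J_1=(1,-2t),\qquad J_2=(2t,1),\\
 P_1=(\tfrac23-2t,\tfrac23+2t),\qquad P_2=(\tfrac23+2t,-\tfrac23+2t).
\end{gather*}
We have $A=A_1$ on the wedge $x_1\ge|x_2-4t|$. We have $A=A_4$ where
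$x_1+x_2\ge-4t$ and, in addition, $x_1\le0$ or $x_2\ge x_1+4t$. Within the
square $[-1,1]^2$, the set $\{A=H_1\}$ is the broken line $J_1P_1J_2$, and
$\{A=H_2\}$ is the broken line $J_1P_2(-J_2)$. Outside the square, $U=H_1$ on
the quadrant $\{x_1\ge1,\ x_2\le1\}$ and $U=H_2$ on
$\{x_1\le1,\ x_2\le-1\}$. The rest follows by reflection in the origin; see
Figure~\ref{fig}. In particular, $U=A_1$ on the quadrilateral $OP_2J_1P_1$,
and $U=A_4$ on the pentagon $(-O)OP_1J_2(-P_2)$.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=2.3]
\draw[dotted] (-1,-1) rectangle (1,1);
\foreach \a in {0,180}{
\begin{scope}[rotate=\a]
\draw[very thick] (.08,1)--(.587,.747)--(1,-.08)--(1,-1.5);
\draw[very thick] (0,.16)--(.747,-.587);
\draw[dashed] (0,0)--(0,.16)--(.587,.747);
\draw[dashed] (1,-.08)--(.747,-.587)--(-.08,-1)--(-1.7,-1);
\end{scope}}
\node at (.55,.08) {$A_1$};\node at (.03,-.6) {$A_2$};
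\node at (-.55,-.08) {$A_3$};\node at (-.03,.62) {$A_4$};
\node at (1.35,.4) {$H_1$};\node at (.35,-1.27) {$H_2$};
\node at (-1.35,-.4) {$H_3$};\node at (-.45,1.27) {$H_4$};
\node[right] at (1,-.08) {\scriptsize$J_1$};
\node[above] at (.08,1) {\scriptsize$J_2$};
\node[right] at (.587,.8) {\scriptsize$P_1$};
\node[below] at (.8,-.587) {\scriptsize$P_2$};
\node[left] at (.02,.2) {\scriptsize$O$};
\end{tikzpicture}
\caption{The pieces of $U$ in the plane $x_3=1$, with $t$ exaggerated. Convex
creases are solid and concave creases are dashed.}\label{fig}
\end{figure}

Up to symmetries, the convex creases of $U$ are the following four sectors
$\alpha_i$. Near the relative interior of $\alpha_i$ we have
$U=m_i:=a_i\vee b_i$.
$$
\begin{array}{c|c|c}
 i&\alpha_i&a_i,\ b_i\\ \hline
 0&\{x_1=x_3,\ x_2\le-2t|x_3|\}&H_1,\ H_2\\
 1&[P_1,J_1]&H_1,\ A_1\\
 2&[P_1,J_2]&H_1,\ A_4\\
 3&[O,P_2]&A_1,\ A_2
\end{array}
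$$
The sector $\alpha_0$ is bounded by the rays $J_1$ and $\varsigma J_1$. The
purpose of taking $t>0$ is to make its angle less than $\pi$. Near the
boundary rays we have
\begin{equation}\label{e:local}
\begin{gathered}
 U=m_0\wedge m_1\ \text{ at }J_1,\qquad U=m_1\wedge m_2\ \text{ at }P_1,\\
 U=m_2\wedge H_4\ \text{ at }J_2,\qquad U=m_3\wedge H_2\ \text{ at }P_2,\qquad
 U=m_3\wedge A_4\ \text{ at }O.
\end{gathered}
\end{equation}
In each case the three forms involved agree exactly on the line containing the
ray.

\subsection{The weights}\label{s:3.2}

Put $F(H_k)=1$ and $F(A_k)=F(A_k')=0$. For $q\in\R^3$ let $[q]$ be the set of
those $p\in\PP_0$ which maximize $q\cdot p-F(p)$. The vertex set of any face
of the convex hull of $[q]$ equals $[q']$ for some $q'$ arbitrarily close to
$q$. Direct evaluation gives
$$
\begin{array}{ll}
 q_0=(0,3,0):&[q_0]=\{H_1,H_2\},\\
 q_1^\circ=(-1,2+2t,-1):&[q_1^\circ]=\{H_1,H_2,A_1\},\\
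 q_2^\circ=(2,0,0):&[q_2^\circ]=\{H_1,H_4,A_4,A_4'\},\\
 q_3=(-s,s,0):&[q_3]=\{A_1,A_1',A_2,A_2'\},
\end{array}
$$
for small $s>0$. The second and third sets are affinely independent. The last
is the vertex set of a rectangle with two sides parallel to $e_3$, and
$[A_1,A_2]$ is one of its diagonals.

The vectors
$$
 \mathbf n_1^\circ=(\tfrac23,\,2t,\,-\tfrac49-4t^2),\qquad
 \mathbf n_2^\circ=(-2t,\,\tfrac23,\,-\tfrac49-4t^2)
$$
are orthogonal to the sectors $[P_1,P_2]$ and $[P_1,-P_2]$, respectively. The
form $\mathbf n_i^\circ$ is positive on $J_i$ and negative on $\pm O$.
Moreover,
$$
 q_1^\circ\cdot\mathbf n_1^\circ=-\tfrac29+4t+8t^2<0,\qquad
 q_2^\circ\cdot\mathbf n_2^\circ=-4t<0\,.
$$
Hence we can choose rational $\mathbf n_i$ near $\mathbf n_i^\circ$, vectors
$q_i$ near $q_i^\circ$, and $s>0$ small, such that the following holds. We
have $[q_i]=\{a_i,b_i\}$ for $i=1,2$. Away from the origin, $\mathbf n_1$ is
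positive on $\alpha_1$ and negative on $\alpha_3$, while $\mathbf n_2$ is
positive on $\alpha_2$ and negative on $\sigma^2\alpha_3$. Finally,
\begin{equation}\label{e:strict}
 (q_1-q_3)\cdot\mathbf n_1<0,\qquad(q_2-\sigma^2q_3)\cdot\mathbf n_2<0\,.
\end{equation}

Let $\mathcal G$ be the group of order eight generated by the orthogonal maps
$p\mapsto p^*$ and $\varsigma$. It preserves $\PP_0$ and $F$. Each
$p\in\PP_0$ lies in a $\mathcal G$-image of $[q_2^\circ]$. So there are
$\mu\in(0,\frac12]$ and vectors $q^p$ such that $[q]=\{p\}$ for all
$q\in\overline B(q^p,2\mu)$.

Now we add the slopes of the bevels. Put $\ell_0=-x_2/(2t)$ and
$\ell_1=\ell_2=\ell_3=x_3$. Then $\ell_i>0$ on $\alpha_i\smallsetminus\{0\}$,
and $\ell_i=\ell_j$ on $\alpha_i\cap\alpha_j$. For small rational $\tau>0$
define
$$
 \lambda_i=\tfrac12(a_i+b_i)+\tau\ell_i,\qquad
 F(\lambda_i)=F(a_i)+q_i\cdot(\lambda_i-a_i).
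$$
Let $\PP$ consist of $\PP_0$ and the $\mathcal G$-orbits of the $\lambda_i$,
with $F$ extended invariantly.

\begin{lemma}\label{l:weights}
If $\tau$ is small, then $\overline B(q^p,2\mu)\subset C_p$ for $p\in\PP_0$,
and there are unit vectors $v_i$ such that
$q_i+\xi v_i\in C_{a_i}\cap C_{b_i}\cap C_{\lambda_i}$ for all $\xi\in\R$ near
$0$.
\end{lemma}

\begin{proof}
The orbits of the pairs $(q_i,\lambda_i)$ have $4,8,8$ and $4$ elements
$(q,\lambda)$. The corresponding $24$ sets $[q]$ are
\begin{gather*}
 \{H_k,H_{k+1}\};\qquad\{H_k,A_k\},\ \{H_{k+1},A_k'\};\qquad
 \{H_{k+1},A_k\},\ \{H_k,A_k'\};\\
 \{A_k,A_k',A_{k+1},A_{k+1}'\}.
\end{gather*}
None of them is contained in another. The point $(\lambda,F(\lambda))$ is
within $O(\tau)$ of the mean of the points $(p,F(p))$, $p\in[q]$. Therefore,
if $[q]\not\subset[q']$ and $\tau$ is small,
$$
 q'\cdot\lambda-F(\lambda)<\max_{p\in\PP_0}\big(q'\cdot p-F(p)\big).
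$$
This holds uniformly for $q'\in\overline B(q^p,2\mu)$, which proves the first
claim. It also shows that the maximum of $q_i\cdot p-F(p)$ over $\PP$ is
attained exactly on $[q_i]\cup\{\lambda_i\}$. This set lies in an affine
plane, and we take $v_i$ normal to that plane.
\end{proof}

\subsection{Bevelling the convex creases}

We complete the proof of Proposition~\ref{p:barrier}. All definitions below
are extended by the symmetries of $U$, and $\tau$ is taken sufficiently small.

\emph{The function $M$.} Put $M_i=m_i\vee(\lambda_i-1)$. Then $M_i=m_i$
outside the thin cone $\{|a_i-b_i|<2\tau\ell_i\}$. Define $M$ near the convex
creases by replacing $m_i$ with $M_i$, both in the formula $U=m_i$ and in
\eqref{e:local}, and put $M=U$ elsewhere. The modified formulas
\eqref{e:local} differ from $U$ only within angle $O(\tau)$ of the convex
creases. Near $\alpha_i$ they agree with $M_i$, except within angle $O(\tau)$
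of the boundary ray. So the local definitions fit together. Clearly $M\ge U$,
with equality near $0$.

Choose $G$ so large that $\tau\ell_i>1$ on
$\alpha_i\smallsetminus\operatorname{int}G$. On this set $M>U$, except on the
rays $J_2$, $P_2$ and $O$. Near the points of these rays outside
$\operatorname{int}G$, the function $M$ is a single form $p\in\PP_0$, and we
use the constant flux $q^p$. Near a point that lies on no convex crease of
$U$, we use the flux $q^{\nabla U}$ for $U$. It jumps only on concave creases.
This proves~(c).

\emph{The flux.} Let $\tilde q_i(x)=q_i-\nu(v_i\cdot x)v_i$, so that
$\dv\tilde q_i=-\nu$. For small $\nu>0$, Lemma~\ref{l:weights} shows that
$\tilde q_i(x)\in C_{a_i}\cap C_{b_i}\cap C_{\lambda_i}$ on $\widehat G$, and
the inequalities \eqref{e:strict} remain true there for the perturbed fields.
We first define $q$ on the faces of $U$.
\begin{enumerate}
\item On the face $A_1$ let $q=\tilde q_1$ where $\mathbf n_1\cdot x>0$, and
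$q=\tilde q_3$ where $\mathbf n_1\cdot x<0$.
\item On the face $A_4$ let $q=\tilde q_2$ where $\mathbf n_2\cdot x>0$. Where
$\mathbf n_2\cdot x<0$ use the image of $\tilde q_3$ under $\sigma^2$.
\item The planes $\{\lambda_1=\lambda_2\}$ and $\{\lambda_0=\lambda_1\}$
contain $P_1$ and $J_1$, respectively. In $\{x_3=1\}$, follow them from these
points into the face $H_1$, until they reach the concave crease $x_2=1$. This
happens at $x_1=1-4t$ and at $x_1=\frac32+t+O(\tau)$. The two resulting
sectors cut the face into three parts, adjacent to $\alpha_2$, $\alpha_1$ and
$\alpha_0$. On these parts let $q=\tilde q_2$, $\tilde q_1$ and $\tilde q_0$.
\end{enumerate}
Now pass to $M$. On the new face $\lambda_i-1$ we put $q=\tilde q_i$. An old
face can gain points only within angle $O(\tau)$ of a ray in \eqref{e:local},
and the face $H_1$ gains none near $P_1$ and $J_1$. In all other cases $q$ is
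given on that face, near that ray, by a single formula, which we keep. Thus
$q$ is a flux for $M$ on $\widehat G$.

Every convex crease of $M$ is part of a crease of some $M_i$, and we claim
that $q=\tilde q_i$ on both of its sides. This is clear from the construction,
except on the side of $H_1$ near $P_1$ and $J_1$. There $M=M_i\wedge M_j$, and
we must check that $\lambda_i\le\lambda_j$ on the crease. At its points
$$
 b_i\vee(\lambda_i-1)=H_1\le b_j\vee(\lambda_j-1).
$$
If $\lambda_j-1\ge H_1$, we are done. Otherwise $b_i\le H_1\le b_j$. On this
wedge $b_j-b_i$ is comparable to the distance from the axis, whereas
$\ell_j-\ell_i$ vanishes on the axis. Hence
$\lambda_j-\lambda_i=\frac12(b_j-b_i)+\tau(\ell_j-\ell_i)\ge0$.

So convex creases contribute nothing to $\dv q$, and concave creases
contribute nonpositively. The interfaces in 1.\ and 2.\ contribute negatively
by \eqref{e:strict}. An interface in 3.\ is crossed from the side of
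$\tilde q_i$ to that of $\tilde q_j$ in the direction $\lambda_i-\lambda_j$,
and $(\tilde q_j-\tilde q_i)\cdot(\lambda_i-\lambda_j)\le0$ by \eqref{e:mono}.
Therefore $\dv q\le-\nu$, which is (b).

Finally, multiply $U$, $M$, the slopes and the weights by a common denominator
$D$ of the slopes. The sets $C_p$ do not change. Choose $L$ such that $U$, $M$
and all $p\in\PP$ are $(L-1)$-Lipschitz for $|\cdot|_\infty$. Add the slopes
$\pm20Le_i$, with a common weight so large that all the inclusions in sets
$C_p$ used above remain true. The set $C_{\pm20Le_i}$ contains
$\overline B(\pm\xi e_i,1)$ for large $\xi$. This gives (d). \qed

\section{The Periodic Potential}\label{s:4}

\subsection{Definition of the potential}

Choose a finite $\sigma$-invariant set of nonzero vectors $k\in\Z^3$ that
contains the $e_i$, the differences of distinct slopes, and the normals $k$ of
the rational planes that occur in the fluxes fixed in Section~\ref{s:2.2}. The
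planes $\{k\cdot x\in\Z\}$ cut $\R^3$ into bounded open convex \emph{cells}.
There are finitely many cells modulo $\Z^3$. The graphs of the functions
$p\cdot x+j$, with $p\in\PP$ and $j\in\Z$, are called \emph{sheets}. Over a
cell, distinct sheets are disjoint.

In each cell $Z$ take a closed ball $B_Z$ about the barycentre, and a smooth
radial function $\beta_Z$ supported in $B_Z$ with $\int\beta_Z=|Z|$. We use
the same radius and, up to a factor, the same profile for all cells. Choose
$d_0>0$ such that distinct sheets have vertical distance greater than $4d_0$
over every $B_Z$. Let $\eta$ be smooth, even and $1$-periodic, with
$\eta(s)=1$ for $|s|\le d_0$ and $\eta(s)=0$ for $\dist(s,\Z)\ge2d_0$.

Let $\kappa\in(0,\frac1{10})$ be a parameter, to be chosen in
Section~\ref{s:5.3}. Constants that may depend on it are written $C_\kappa$.
Put $c_p=F(p)+\frac12(\kappa-1)|p|^2$ and $V=V_0+KV_1$, where
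$$
 V_0(x,u)=\sum_Z\beta_Z(x)\sum_{p\in\PP}c_p\,\eta(u-p\cdot x),\qquad
 V_1(x,u)=\prod_{p\in\PP}\sin^2\pi(u-p\cdot x).
$$
The function $V$ is smooth and $\Z^4$-periodic, and $V(\sigma x,-u)=V(x,u)$.
For $|s|\le d_0$ we have
\begin{equation}\label{e:near}
 V_0(x,p\cdot x+s)=c_p\beta_Z(x)\ \text{ on }Z,\qquad
 V_1(x,p\cdot x+s)\ge s^2/C\ \text{ on }B_Z\,.
\end{equation}

\subsection{The energy of one layer}

For small $d>0$ let $T\colon[0,1]\to[0,1]$ be the continuous function that is
$0$ on $[0,d]$, $1$ on $[1-d,1]$, and affine in between. We write
$$
 \DD(\phi;Z)=\int_Z|\nabla\phi|^2+\dist(\phi,\Z)^2,\qquad
 \DD(\phi)=\DD(\phi;\R^3).
$$

\begin{lemma}\label{l:cell}
There are $d\in(0,\min\{d_0,\kappa\})$ and $K\ge1$ with the following
property. Let $Z$ be a cell, $p\in\PP$, $\mu'\in\{0,\mu\}$, $|q|\le q_{\max}$
and $\overline B(q,2\mu')\subset C_p$. Then every $\phi\in H^1(Z;[0,1])$
satisfies, with $\chi=T\circ\phi$,
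\begin{multline}\label{e:cell}
 \int_Z\tfrac12|\nabla\phi|^2+V(x,p\cdot x+\phi)-V(x,p\cdot x)\\
 \ge\int_Z\Big(\big(q+(\kappa-1)p\big)\cdot\nabla\chi+\mu'|\nabla\chi|\Big)
 +\frac1K\,\DD(\phi;Z).
\end{multline}
\end{lemma}

\begin{proof}
Modulo $\Z^3$ there are finitely many cells $Z$ and nonconstant functions
$\phi_\infty=(p'-p)\cdot x+j$, with $p,p'\in\PP$ and $j\in\Z$, that map $Z$
into $[0,1]$. For each of them $\int_ZT'(\phi_\infty)\to|Z|$ as $d\to0$. Fix
$d$ so small that in all these cases
\begin{equation}\label{e:d}
 (q_{\max}+|p|)\,|p'-p|\,\Big|\int_Z\big(T'(\phi_\infty)-1\big)\Big|
 \le\tfrac\kappa4|Z|\,.
\end{equation}
Note that $T'\le\sqrt2$.

Suppose that \eqref{e:cell} fails for a sequence $K\to\infty$ and functions
$\phi=\phi_K$. We may assume that $Z$, $p$ and $\mu'$ are fixed and that $q$
converges. The failure implies that $\int_Z|\nabla\phi|^2$ and
$K\int_ZV_1(x,p\cdot x+\phi)$ are bounded. So a subsequence converges weakly
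in $H^1$ and strongly in $L^2$ to a function $\phi_\infty$ for which the graph
of $p\cdot x+\phi_\infty$ lies in the union of the sheets. These are disjoint
over the connected set $Z$. Hence $\phi_\infty=\xi\cdot x+j$, where $\xi=p'-p$
for some $p'\in\PP$.

\emph{Case 1: $\xi\ne0$.} Then $|\xi|\ge1$. As $\mu'\le\frac12$, Young's
inequality gives
$$
 \mu'|\nabla\chi|\le\sqrt2\mu'\big(|\xi|+|\nabla\phi-\xi|\big)
 \le2\mu'|\xi|+\tfrac12|\nabla\phi-\xi|^2.
$$
By weak convergence,
$\int_Z(|\nabla\phi|^2-|\nabla\phi-\xi|^2)\to|Z||\xi|^2$ and
$\int_Z\nabla\chi\to\xi\int_ZT'(\phi_\infty)$. Use $V_1\ge0$, \eqref{e:near}
and \eqref{e:d}. The left side of \eqref{e:cell} minus the right side then has
lower limit at least $|Z|$ times
\begin{multline*}
 \tfrac12|\xi|^2+c_{p'}-c_p-\big(q+(\kappa-1)p\big)\cdot\xi-2\mu'|\xi|
 -\tfrac\kappa4\\
 =\big(F(p')-F(p)-q\cdot\xi-2\mu'|\xi|\big)+\tfrac\kappa2|\xi|^2-\tfrac\kappa4
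 \ \ge\ \tfrac\kappa4\,.
\end{multline*}
This is a contradiction.

\emph{Case 2: $\xi=0$.} Then $\phi_\infty$ is $0$ or $1$. We treat the first
case; the second is the same with $1-\phi$ in place of $\phi$. Let
$Y=\{\phi>d\}$, so that $|Y|\to0$. For large $K$ the function $(\phi-d/2)_+$
vanishes on half of $Z$. The Sobolev--Poincar\'e inequality gives
$|Y|^{1/3}\le C_\kappa\|\nabla\phi\|_2^2$, and hence
$|Y|\le o(1)\|\nabla\phi\|_2^2$. The contributions of $V_0$ and of
$\nabla\chi$ to \eqref{e:cell} are supported in $Y$. They are bounded by
$$
 C\big(|Y|+|Y|^{1/2}\|\nabla\phi\|_2\big)\le o(1)\|\nabla\phi\|_2^2\,.
$$
By \eqref{e:near} we have
$\int_{B_Z}\phi^2\le|Y|+C\int_ZV_1(x,p\cdot x+\phi)$. So Poincar\'e's
inequality yields
$$
 \DD(\phi;Z)\le C\int_Z|\nabla\phi|^2+V_1(x,p\cdot x+\phi)
$$
for large $K$. Thus \eqref{e:cell} holds for large $K$, again a contradiction.
\end{proof}

From now on $d$ and $K$, and hence $V$, are determined by $\kappa$. We write
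$f_0=\frac12|p|^2+V$.

\subsection{Perturbation of the integrand}

Let $f=f_0+h$ be as in \eqref{e:f}. For compactly supported $\phi$ put
$$
 \Delta_f(v,\phi)=\int f(x,v+\phi,\nabla v+\nabla\phi)-f(x,v,\nabla v)\,.
$$

\begin{lemma}\label{l:pert}
Let $\epsilon'=\min\{d/4,1/(4K)\}$. If $\epsilon$ is small, depending on
$\kappa$, then for every admissible $N$ there is a function $\omega$ with
$|\omega|+|\nabla\omega|\le\epsilon'$ such that
$$
 \big|\Delta_f(N+\omega,\phi)-\Delta_{f_0}(N,\phi)\big|
 \le\epsilon'\big(\DD(\phi)+|\Gamma_2\cap\spt\phi|\big)
$$
for all compactly supported $\phi\in H^1(\R^3;[0,1])$. Here $\Gamma_s$ is the
$s$-neighbourhood of the union $\Gamma$ of the creases of $N$.
\end{lemma}

\begin{proof}
In this proof $o(1)$ refers to $\epsilon\to0$ and is uniform in $N$ and
$\phi$. For $p\in\PP$ the function $p\cdot x$ solves the Euler equation of
$f_0$, because $V_u=0$ on the sheets. The linearized operator
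$-\Delta+V_{uu}(x,p\cdot x)$ is invertible on $T^3$, since its potential is
nonnegative and not identically zero. By the implicit function theorem in
$W^{2,4}(T^3)$, the Euler equation of $f$ has a solution $p\cdot x+\omega_p$
with $\omega_p$ periodic and $\|\omega_p\|_{C^1}=o(1)$. Put
$$
 \omega(x)=\min\{1,\dist(x,\Gamma)\}\;\omega_{\nabla N(x)}(x).
$$
The function
$$
 k(x,s,\xi)=f(x,N+\omega+s,\nabla N+\nabla\omega+\xi)-f_0(x,N+s,\nabla N+\xi)
$$
is $1$-periodic in $s$, and its first and second derivatives in $(s,\xi)$ are
$o(1)$. Let $\psi=\sin(2\pi\phi)/(2\pi)$. Taylor expansion at the integer
nearest to $\phi$ gives
$$
 k(x,\phi,\nabla\phi)-k(x,0,0)=k_s\psi+k_\xi\cdot\nabla\psi
 +o(1)\big(|\nabla\phi|^2+\dist(\phi,\Z)^2\big),
$$
where $k_s$ and $k_\xi$ are evaluated at $(x,0,0)$. By the two Euler
equations, the functional $\psi\mapsto\int k_s\psi+k_\xi\cdot\nabla\psi$
annihilates test functions that vanish on $\Gamma_1$. So we may multiply
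$\psi$ by a $1$-Lipschitz cutoff that is $1$ on $\Gamma_1$ and $0$ outside
$\Gamma_2$. The value of the functional is then at most
$o(1)\int_{\Gamma_2\cap\spt\phi}(1+|\nabla\phi|^2)$ in modulus.
\end{proof}

We fix such an $\epsilon<1$, also so small that $f$ is uniformly convex in
$p$.

\section{Comparison with the Barriers}\label{s:5}

\subsection{The approximating minimizers}

For $R>0$ let $\psi_\pm=U\pm(R-|x|_\infty)_+$. Minimize
$\int_{\{|x|_\infty<R\}}f(x,v,\nabla v)$ among the functions
$v\in H^1_{\rm loc}(\R^3)$ with $\psi_-\le v\le\psi_+$. The minimizers form a
nonempty weakly compact set. Let $u=u_R$ be one for which $\int(u-U)$ is
least. All estimates below are uniform in $R$ and $h$.

\begin{lemma}\label{l:apriori}
The H\"older seminorm of $u$ of exponent $\frac14$ on any unit cube is at most
$C_\kappa$, and
\begin{equation}\label{e:lip}
 |u(x)-u(y)|\le L|x-y|_\infty+C_\kappa\qquad\text{for all }x,y\in\R^3.
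\end{equation}
\end{lemma}

\begin{proof}
For $k\in\Z^3$ the function $u'=u(\cdot+k)+L|k|_\infty$ minimizes between the
translated obstacles, and these lie above $\psi_-$ and $\psi_+$, respectively.
So $u\wedge u'$ competes with $u$, and $u\vee u'$ competes with $u'$. The sum
of the two energies is unchanged, hence $u\wedge u'$ is a minimizer. By the
choice of $u$ we get $u\le u'$. Thus $|u(x+k)-u(x)|\le L|k|_\infty$. In
particular, the mean of $\nabla u$ over each unit cube is bounded by $C$.

Let $v$ be the harmonic replacement of $u$ in an arbitrary ball $B$, and
compare $u$ with $\psi_-\vee(v\wedge\psi_+)$. Since
$|f-\frac12|p|^2|\le C_\kappa$, we find
$$
 \int_B|\nabla u-\nabla v|^2=\int_B|\nabla u|^2-|\nabla v|^2\le C_\kappa|B|\,.
$$
Let $\Phi(\rho)$ be the supremum, over all balls of radius $\rho$, of the mean
square oscillation of $\nabla u$. The interior estimate for harmonic functions
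gives $\Phi(\vartheta\rho)\le\frac12\Phi(\rho)+C_\kappa$ for a universal
$\vartheta\in(0,1)$. As $u=U$ outside a bounded set, $\Phi(\rho)\le C$ for all
large $\rho$. Hence $\Phi\le C_\kappa$ for all radii. By the John--Nirenberg
inequality, $\nabla u$ is bounded by $C_\kappa$ in $L^4$ of each unit cube.
Both claims follow.
\end{proof}

\subsection{Removing one layer}

For $N\in\{U,M\}$ and $r\in\N$ put $N_r(x)=rN(x/r)+1$. This function is
admissible. Let $S_N$ be the union of the cubes $k+[0,1]^3$, $k\in\Z^3$, on
which $\max(u-N_r)>d/2$. For $X\subset\R^3$ put
$$
 s_N(X)=r^{-3}\,|S_N\cap rX|\,.
$$
The set $S_U$ does not depend on $r$, and $S_M\subset S_U$.

\begin{proposition}\label{p:comp}
If $r$ is large, depending on $\kappa$, then
\begin{align}
 s_M(G)&\le C\big(s_M(\widehat G\smallsetminus G)+\kappa\big),\label{e:c1}\\
 s_{N_i}(Q_i)&\le
 C\big(s_{N_i}(\widehat Q_i\smallsetminus Q_i)+\kappa\big)^{3/2}.\label{e:c2}
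\end{align}
\end{proposition}

It is essential that $C$ does not depend on $\kappa$. For this reason we cut
off with sheets, on which $V_1$ vanishes.

\begin{proof}
Let $(N,Q,\mu',\nu')$ be either $(M,G,0,\nu)$ or $(N_i,Q_i,\mu,0)$. In both
cases $N$ has a flux $q$ on $\widehat Q$ of margin $\mu'$ with
$\dv q\le-\nu'$. Write $s=s_N(\widehat Q\smallsetminus Q)$ and
$rQ=\{|x-y|_\infty\le\rho\}$. We may assume that $r\widehat Q\not\subset S_N$,
since otherwise the estimates are trivial.

\emph{Step 1: cutting off.} Let $\Lambda(x)=j+20L|x-k|_\infty$, where
$k\in\Z^3$ and $j\in\Z$ satisfy
\begin{equation}\label{e:range}
 |k-y|_\infty\le\rho/10,\qquad30L\rho\le N_r(y)-j\le40L\rho\,.
\end{equation}
Then $\Lambda<N_r$ for $|x-y|_\infty\le1.1\rho$. Applying \eqref{e:lip} to a
point of $r\widehat Q\smallsetminus S_N$ gives
$$
 u(x)\le N_r(y)+L\big(|x-y|_\infty+6\rho\big)+C_\kappa\,.
$$
So $\Lambda>1+(u\vee N_r)$ for $|x-y|_\infty\ge2.9\rho$, if $r$ is large.

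The function $N'=N_r\vee\Lambda$ is admissible. Put
$\Omega=\{N_r>\Lambda\}$, and let $\Sigma$ be the union of $\partial\Omega$
and of the creases of $\Lambda$ outside $\Omega$, intersected with
$\{|x-y|_\infty\le2.9\rho\}$. The set $\Sigma$ lies in at most $C$ planes.
Each of them is given either by equating a piece of $N_r$ with a piece of
$\Lambda$, or by an equation $x_a-k_a=\pm(x_b-k_b)$ with $a\ne b$. A fixed
unit cube meets such a plane for at most a fraction $C/r$ of the pairs $(k,j)$
in \eqref{e:range}. The unit cubes that meet $\Sigma$ lie in
$r(\widehat Q\smallsetminus Q)$. By averaging we can choose $(k,j)$ such that
\begin{equation}\label{e:cut}
 \mathcal H^2(\Sigma\cap S_N)\le Csr^2.
\end{equation}

\emph{Step 2: the competitor.} Let $\omega$ be given by Lemma~\ref{l:pert} for
$N'$, and put
$$
 W=N'+\omega,\qquad\phi=\min\{(u-W)_+,1\},\qquad\chi=T\circ\phi\,.
$$
These functions are continuous. The support of $\phi$ lies in
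$\{|x-y|_\infty\le2.9\rho\}$, and $\chi=0$ outside $S_N$. Since
$W\ge U\ge\psi_-$, we have $\psi_-\le u-\phi\le u$. So $u-\phi$ is a
competitor for $u$.

On the set $\{0<\phi<1\}$ we have $u-\phi=W$ and $W+\phi=u$. Off this set,
$\phi$ is an integer and $\nabla\phi=0$ almost everywhere. The periodicity of
$f$ in $u$ therefore gives
$$
 \Delta_f(W,\phi)=-\Delta_f(u,-\phi)\le0\,.
$$
The creases of $N'$ lie in at most $C$ planes. So Lemma~\ref{l:pert} implies
\begin{equation}\label{e:upper}
 \Delta_{f_0}(N',\phi)\le\frac1{4K}\DD(\phi)+C\kappa r^2.
\end{equation}

\emph{Step 3: the lower bound.} Let $q'(x)=q(x/r)$ on $\Omega$. Outside
$\Omega$ let $q'$ be the centre of the unit ball fixed in $C_{\nabla\Lambda}$.
On each cell, $N'$ is affine and $q'$ oscillates by at most $C/r$. Apply
Lemma~\ref{l:cell} on each cell, with one of the values of $q'$, and sum. We
obtain
\begin{multline*}
 \Delta_{f_0}(N',\phi)\ge\int q'\cdot\nabla\chi
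 +\Big(\mu'-\frac Cr\Big)\int|\nabla\chi|+\frac1K\DD(\phi)\\
 +\int\nabla N'\cdot\nabla(\phi-\chi+\kappa\chi).
\end{multline*}
We have $|\phi-\chi+\kappa\chi|\le2\kappa$. Integration by parts turns the
last term into an integral over the creases of $N'$, so it is at least
$-C\kappa r^2$. Next, $\nabla\chi=0$ where $\dist(\phi,\Z)<d$. Hence
$\int|\nabla\chi|\le C_\kappa\DD(\phi)$, and
$\frac Cr\int|\nabla\chi|\le\DD(\phi)/(4K)$ for large $r$. Finally,
$\dv q'\le-\nu'/r$ in $\Omega$, and on the rest of $\spt\phi$ the measure
$\dv q'$ is carried by $\Sigma$. By \eqref{e:cut},
$$
 \int q'\cdot\nabla\chi\ge\frac{\nu'}r\int_\Omega\chi-Csr^2.
$$
Together with \eqref{e:upper} this gives
\begin{equation}\label{e:key}
 \frac{\nu'}r\int_\Omega\chi+\mu'\int|\nabla\chi|+\frac1{2K}\DD(\phi)
 \le C(s+\kappa)r^2.
\end{equation}

\emph{Step 4: counting cubes.} A unit cube of $S_N$ that meets $rQ$ lies in
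$\Omega$, and $\max\phi>d/4$ on it. Either $\chi=1$ on the whole cube, or
$\phi$ takes a value in $[d/4,1-d]$ there. In the second case the cube
contributes at least $1/C_\kappa$ to $\DD(\phi)$, by Lemma~\ref{l:apriori}.
So \eqref{e:key} shows that
$$
 |S_N\cap rQ|\le|\Omega\cap\{\chi=1\}|+C_\kappa r^2.
$$
Now \eqref{e:c1} follows from the first term in \eqref{e:key}. Estimate
\eqref{e:c2} follows from the second term and the Sobolev inequality
$|\{\chi=1\}|^{2/3}\le C\int|\nabla\chi|$.
\end{proof}

\subsection{Induction over the scales}\label{s:5.3}

\begin{proposition}\label{p:trap}
If $\kappa$ is chosen sufficiently small, then for all $R$ and $x$
$$
 U^*(x)-\tfrac12|x|-C_\kappa\le u_R(x)\le U(x)+\tfrac12|x|+C_\kappa\,.
$$
\end{proposition}

\begin{proof}
Choose $\theta\le\frac15$ with $1/\theta\in\N$ such that $M=U$ on $5\theta G$.
Let $\delta=\sqrt\kappa$, and consider the statement
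\begin{equation}\label{e:ind}
 |S_U\cap4rG|\le\delta r^3
\end{equation}
for $r$ a power of $1/\theta$. For fixed $R$ it holds for all sufficiently
large $r$, because $S_U$ is bounded. We show that it passes from $r$ to
$\theta r$ whenever $r\ge r_0$, where $r_0$ depends only on $\kappa$.

Assume \eqref{e:ind}. Every point of $\frac72rG$ is within distance
$C\delta^{1/3}r$ of a point outside $S_U$. By \eqref{e:lip},
\begin{equation}\label{e:sup}
 u\le U+C\delta^{1/3}r+C_\kappa\qquad\text{on }\tfrac72rG\,.
\end{equation}
If $\delta$ is small and $r$ is large, then \eqref{e:gap} and \eqref{e:sup}
show that $S_M\cap r(\widehat G\smallsetminus G)$ is covered by the cubes
$rQ_i$. Since $S_M\subset S_{N_i}\subset S_U$ and $\widehat Q_i\subset4G$,
estimate \eqref{e:c2} gives
$$
 s_M(\widehat G\smallsetminus G)\le\sum_is_{N_i}(Q_i)
 \le C(\delta+\kappa)^{3/2}.
$$
By \eqref{e:c1} we get $s_M(G)\le C\delta^{3/2}$. The sets $S_M$ and $S_U$
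agree in $4\theta rG$. Hence
$$
 |S_U\cap4\theta rG|\le C\delta^{3/2}r^3\le\delta(\theta r)^3
$$
if $\delta$ is small. This completes the induction.

Thus \eqref{e:sup} holds for all powers $r\ge r_0$ of $1/\theta$. It follows
that $u\le U+C\delta^{1/3}|x|+C_\kappa$, which is the upper bound for small
$\delta$.

The function $u^*$ minimizes between the obstacles $U^*\pm(R-|x|_\infty)_+$.
Its integrand is again of the form \eqref{e:f}, by the symmetry of $V$, and it
inherits the estimates of Lemma~\ref{l:apriori}. Beyond these estimates, we
used only that the lower obstacle is at most $U$, and that the minimizer is at
most $U$ outside a bounded set. Both facts hold for $u^*$, since $U^*\le U$.
So $u^*$ satisfies the upper bound as well. As $U^{**}=U$, this is the lower
bound for $u$.
\end{proof}

\section{Proofs of Theorems \ref{t:metric} and \ref{t:moser}}\label{s:6}

\subsection{Proof of Theorem \ref{t:moser}}

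Fix $\kappa$ as in Proposition~\ref{p:trap}. This fixes $V$ and $\epsilon$. On
any given ball, $u_R$ does not touch the obstacles once $R$ is large. There it
is an unconstrained local minimizer: a competitor may first be truncated at
fixed integer heights without increasing the energy, since a local minimizer
with bounded boundary values is bounded in terms of these values and the ball.
By Lemma~\ref{l:apriori} the oscillation of $u_R$ on unit cubes is uniformly
bounded. Periodicity, interior regularity for minimizers (see \cite{LU} and
\cite[Section~3]{M2}) and the Schauder estimates then give uniform bounds for
$\nabla u_R$ in $C^{1,1/2}$. So a subsequence converges in $C^2_{\rm loc}$ to
a smooth minimal solution $u$. Its first and second derivatives are bounded
independently of $h$.

By Propositions \ref{p:trap} and \ref{p:barrier}(a),
$$
 u(\pm re_1)\ge\tfrac12r-C_\kappa,\qquad u(\pm re_2)\le-\tfrac12r+C_\kappa\,.
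$$
An affine function $\ell$ has the same sum of values at $\pm re_1$ as at
$\pm re_2$. Hence $\sup_{|x|\le r}|u-\ell|\ge\frac12r-C_\kappa$, and $u$ is
asymptotically nonflat. \qed

\subsection{Proof of Theorem \ref{t:metric}}

First let $n=3$. Choose a trigonometric polynomial $V'$ such that
$\|V'-V\|_{C^3}$ is less than half the constant $\epsilon$ of
Theorem~\ref{t:moser}. For $k\in\N$ large put
$$
 a(x,x_4)=1+k^{-2}V'(x,kx_4),\qquad g=a^{2/3}g_{\rm eucl}\,.
$$
Then $\|a-1\|_{C^{1,\gamma}}=O(k^{\gamma-1})$, and the perimeter $\Per$ of $g$
is the Euclidean perimeter with weight $a$. The graph of a function $v/k$ has
area $\int(1+k^{-2}f_k(x,v,\nabla v))$, where
$$
 f_k(x,v,p)=\big(k^2+V'(x,v)\big)\sqrt{1+|p|^2/k^2}-k^2.
$$
As $k\to\infty$, $f_k$ tends to $f'=\frac12|p|^2+V'$ in $C^3$ on compact sets.
Let $L'$ be a constant to be specified. Let $\zeta_0(p)$ be a smooth cutoff
with compact support that equals $1$ for $|p|\le L'$. For large $k$,
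Theorem~\ref{t:moser} applies to $f=f'+\zeta_0(f_k-f')$. Let $u$ be the
resulting solution, and put $w=u/k$. Then $w$ is asymptotically nonflat, and
$|\nabla w|+|\nabla^2w|\le C/k$. Here and below $C$ may depend on $V$ and
$V'$, but not on $k$ or $L'$.

It remains to show that $E=\{x_4<w(x)\}$ minimizes perimeter. Let $E'$ differ
from $E$ in a bounded set. All perimeters are taken in a vertical cylinder
over a sufficiently large ball. We use the inequality
\begin{equation}\label{e:sub}
 \Per(X\cap Y)+\Per(X\cup Y)\le\Per X+\Per Y\,.
\end{equation}
It reduces the problem to the cases $E'\supset E$ and $E'\subset E$. These are
analogous, and we treat the first.

The translation by $e=e_4/k$ is an isometry of $g$. For $j\ge0$ put
$E_j=(E'-je)\cup E$ and $B_j=E_j\cap(E+e)$. Since $E_j\cup(E+e)=E_{j+1}+e$,
inequality \eqref{e:sub} gives
$$
 \Per B_j-\Per E\le\Per E_j-\Per E_{j+1}\,.
$$
We have $E_0=E'$, and $E_j=E$ for large $j$. Summing over $j$, we see that it
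suffices to treat competitors with $E\subset E'\subset E+e$.

Choose a compactly supported $\zeta\colon\R^3\to[0,1]$ with
$\|\zeta\|_{C^2}\le C$ that equals $1$ on the projection of
$E'\smallsetminus E$. Let $B$ minimize $\Per$ among the sets between $E$ and
$E^+=\{x_4<w+\zeta/k\}$. Then $\Per B\le\Per E'$. Extend the unit normals of
$\partial E$ and $\partial E^+$ to fields independent of $x_4$, and multiply
them by $a$. The resulting fields have Euclidean divergence at most $C/k$ in
modulus. By the divergence theorem, replacing a set $X$ by $(X\cup E)\cap E^+$
increases its perimeter by at most $C/k$ times the volume changed. Hence
$$
 \Per B\le\Per X+\tfrac Ck\,|X\mathbin\triangle B|
$$
for every compact perturbation $X$ of $B$. As $|\nabla a|\le C/k$, the
Euclidean generalized mean curvature of $\partial B$ is at most $C/k$.

Over each unit ball, $\partial B$ lies in a horizontal slab of height $C/k$.
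Comparison with $E$ shows that its area there exceeds the volume of the ball
by at most $C/k$. We apply Allard's theorem, together with the estimate of the
tilt excess by height and mean curvature \cite[\S\S22--24]{Si}. For large $k$
it shows that $\partial B$ is the graph of a $C^1$ function $v/k$ with
$|\nabla v|\le C$.

Now let $L'$ exceed this constant and the bound for $|\nabla u|$. Then $f=f_k$
along both $u$ and $v$, and $v-u$ has compact support. The minimality of $u$
gives $\Per E\le\Per B\le\Per E'$. This proves the theorem for $n=3$.

For $n>3$ regard $a$ and $w$ as independent of the additional variables, and
put $g=a^{2/n}g_{\rm eucl}$. The weighted perimeter of a set is at least the
integral of the weighted perimeters of its four-dimensional slices, with
equality for $E\times\R^{n-3}$. So this set minimizes perimeter. \qed

\end{document}
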